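\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem*{df}{Definition}
\newtheorem*{ex}{Example}
\newcommand{\E}{\operatorname{\bf E}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Digit sums of large multiples]
{Joint Equidistribution of Digit Sums of Multiples of Integers and Primes, in the Optimal Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s_q$ be the sum-of-digits function in base $q$. We show that $s_q(A_1n),\dots,s_q(A_dn)$, $n<N$, are jointly equidistributed in residue classes (to moduli coprime to $q-1$), with a power saving, uniformly for all distinct multipliers $A_j\le N^{1-\ep}$ coprime to $q$. The same holds when $n$ runs through the primes. Both statements fail for multipliers of size $N$. For multipliers composed of fixed primes, any power of $N$ is admissible. We also obtain a joint local limit theorem that is uniform for $A_j=N^{o(1)}$, and we apply the results to $p$-adic valuations of Catalan-like sequences with growing parameters.
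\end{abstract}

\maketitle

\section{Introduction}

In \cite{DK}, Drmota and Krattenthaler derive divisibility properties of ratios of factorials from a central limit theorem for the vector
\begin{equation}\label{vec}
\big(s_q(A_1n),\dots,s_q(A_dn)\big),\qquad n<N,
\end{equation}
where $s_q$ is the sum of digits in base $q$. For $q=2$ this theorem goes back to Schmidt \cite{Schmidt} and Schmid \cite{Schmid}. In these results the multipliers $A_j$ are fixed.

In multiplicative problems, such as Gelfond's problem \cite{Ge} on the digits of primes, one meets \eqref{vec} with multipliers as large as a power of $N$. Dartyge and Tenenbaum \cite{DT} estimated the exponential sums attached to \eqref{vec} with explicit dependence on the $A_j$, but their saving deteriorates as the $A_j$ grow. Later advances rely on averaging over the multipliers. This is the case for the solution of Gelfond's problem by Mauduit and Rivat \cite{MR}, and for the results of Fouvry and Mauduit \cite{FM} and Spiegelhofer \cite{Sp} on the level of distribution. To our knowledge, for $d\ge2$ no equidistribution theorem was known that covers every tuple of multipliers up to $N^\delta$, for any $\delta>0$.

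\medskip
Our main aim is to prove such a theorem for every $\delta<1$, with a power saving whose exponent does not depend on the multipliers; see Theorem~\ref{main} in Section~\ref{S2}. The range is best possible, because
\begin{equation}\label{sharp}
s_q\big((q^k-1)n\big)=k(q-1)\qquad\text{for }1\le n\le q^k.
\end{equation}
The theorem follows from a criterion (Theorem~\ref{crit}) that applies to multipliers of any polynomial size. In Section~\ref{S3} we show that the same criterion governs sums over primes. This extends the Mauduit--Rivat theorem to the vector \eqref{vec}, again for all $A_j\le N^{1-\ep}$. In Section~\ref{S4} we go beyond $N$. We obtain level of distribution $1$ for each individual modulus composed of fixed primes not dividing $q$, and an explicit description of the possible exceptional moduli in general. Section~\ref{S5} turns the central limit theorem of \cite{DK} into a local limit theorem, uniform for $A_j=N^{o(1)}$; we do not prove a limit law for larger multipliers. Section~\ref{S6} returns to ratios of factorials.

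From Spiegelhofer \cite{Sp} we take the idea of removing blocks of digits by repeated differencing until only a Gowers norm remains. Gowers norms of a fixed digital function were estimated in \cite{Ko,BKM}. What is new here is a way of removing blocks that needs no averaging over the multipliers, and an induction in which this removal proves the required Gowers norm estimate, uniformly in the multipliers.

\section{A uniform equidistribution theorem}\label{S2}

We fix $q\ge2$ and $d\ge1$. By \emph{multipliers} we always mean pairwise distinct positive integers coprime to $q$. We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from $x$ to $\Z$, $L=\log_qN$, and $\E_{n<N}$ for the mean over the integers $0\le n<N$. Implied constants and the positive constants $c,c_1,\dots$ may depend on $q$, $d$ and the fixed parameters $\ep,\eta,C,r$ below. They do not depend on the multipliers, shifts or frequencies. We may always assume that $N$ is large.

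Given multipliers $A_j$, integers $B_j\ge0$ and real numbers $\alpha_j,\beta$, put
\[
f(n)=e\Big(\beta n+\sum_{j=1}^d\alpha_js_q(A_jn+B_j)\Big),
\qquad \kappa=\|(q-1)\alpha_1\|^2 .
\]

\begin{theo}\label{main}
Let $0<\ep<1/2$, and assume one of the following:
\begin{enumerate}
\item[(i)] $A_j,B_j\le N^{1-\ep}$ for all $j$, and $A_1$ is the largest multiplier;
\item[(ii)] $A_j,B_j\le N^{1/2-\ep}$ for all $j$.
\end{enumerate}
Then
\begin{equation}\label{est}
\sum_{n<N}f(n)\ll N^{1-c\kappa}.
\end{equation}
\end{theo}

Since $s_q(m)\equiv m \pmod{q-1}$, a term with $(q-1)\alpha_j\in\Z$ can be absorbed into $\beta n$, up to a constant. After discarding such terms and reordering, (i) gives a power saving as soon as some $(q-1)\alpha_j$ is not an integer. Taking $\alpha_j\in m_j^{-1}\Z$, we get the following.

\begin{cor}\label{res}
Let $m_1,\dots,m_d$ be fixed positive integers coprime to $q-1$. There is $c'=c'(q,d,\ep,m_1,\dots,m_d)>0$ such that, for all $A_j,B_j\le N^{1-\ep}$ and all integers $k_j$,
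\[
\#\{n<N: s_q(A_jn+B_j)\equiv k_j \ (\mathrm{mod}\ m_j),\ 1\le j\le d\}
=\frac{N}{m_1\cdots m_d}+O(N^{1-c'}).
\]
\end{cor}

The proof needs only one block of digits of $A_1n$ that has no accidental relation with any single other block.

\begin{df}
An integer $u\ge0$ is \emph{$(N,\eta)$-isolated} for $(A_1,\dots,A_d)$ if every non-zero number of the form
\begin{equation}\label{gam}
\gamma=aA_1q^{-u}+bA_jq^{-v},
\end{equation}
with integers $1\le j\le d$, $v\ge0$, $0<|a|\le N^\eta$, $|b|\le N^\eta$, satisfies $\|\gamma\|\ge N^{-1+\eta}$.
\end{df}

The property persists when $\eta$ is decreased. Taking $b=0$, we see that it implies $N^\eta<q^u\le A_1N$.

\begin{theo}\label{crit}
Let $C,\eta>0$ and $A_j\le N^C$. If $u$ is $(N,\eta)$-isolated and $B_j\le q^uN^{-\eta}$ for all $j$, then \eqref{est} holds. If $d=1$, the condition on $B_1$ may be replaced by $B_1<A_1$.
\end{theo}

Theorem~\ref{main} follows from this by the next lemma.

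\begin{lemma}\label{iso}
Let $\eta=\ep/10$. Put $u=\lfloor(1-\ep/2)L\rfloor$ in case {\rm(i)} and $u=\lfloor L/2\rfloor$ in case {\rm(ii)} of Theorem~\ref{main}. For large $N$, the integer $u$ is $(N,\eta)$-isolated and $B_j\le q^uN^{-\eta}$.
\end{lemma}

\begin{proof}
In both cases we have, for all $j$,
\[
A_j,B_j\le q^{u+1}N^{-\ep/2},\qquad q^uA_j/A_1\le N^{1-\ep/2}.
\]
This gives the bound for $B_j$. Let $\gamma$ be as in \eqref{gam}. If $q^v>N^{1-\eta}$, the second term of $\gamma$ is at most $N^{2\eta-\ep/2}$ times the first in absolute value. Hence $N^{-1+\eta}\le q^{-u}/2\le|\gamma|\le1/2$.

If $q^v\le N^{1-\eta}$, then $\gamma$ has denominator at most $N^{1-\eta}$, so we need only consider $\gamma\in\Z$. In that case either $v\ge u$ or $q^{u-v}\mid a$. Thus $q^{-v}\le N^\eta q^{-u}$ and $|\gamma|\le2qN^{2\eta-\ep/2}<1$, so that $\gamma=0$.
\end{proof}

We turn to the proof of Theorem~\ref{crit}. For real $x$, let $\sigma_\lambda(x)=s_q(\lfloor q^\lambda\{x\}\rfloor)$ be the sum of the first $\lambda$ digits after the point. Then
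\begin{equation}\label{coc}
\sigma_{\lambda+\mu}(x)=\sigma_\lambda(x)+\sigma_\mu(q^\lambda x).
\end{equation}
Write $\Delta_hF(y)=F(y+h)\overline{F(y)}$ and $\Delta_{h_1,\dots,h_r}=\Delta_{h_1}\cdots\Delta_{h_r}$. For real arguments we define
\[
F_\nu(y)=e\Big(\sum_{j=1}^d\alpha_j\sigma_\nu\Big(\frac{A_jy+B_j}{q^\nu}\Big)\Big),
\qquad
\Phi_\nu(y_0,\dots,y_r)=\Delta_{y_1,\dots,y_r}F_\nu(y_0).
\]
The following is our uniform Gowers norm estimate.

\begin{prop}\label{gow}
Let $r\ge1$, $B_j=0$, $A_j\le q^{\lambda/32}$ and $\gcd(A_1,\dots,A_d)=1$. Put $\kappa^*=\max_j\|(q-1)\alpha_j\|^2$ and $\mathbf n=(n_0,\dots,n_r)$. Then
\[
\E_{n_1,\dots,n_r<q^\lambda}\ \sup_{\xi\in[0,1)^{r+1}}
\big|\E_{n_0<q^\lambda}\Phi_\lambda(\mathbf n+\xi)\big|\ll q^{-c\kappa^*\lambda}.
\]
\end{prop}

We shall prove it by induction on $d$, using Proposition~\ref{elim} below. First we need a carry lemma that makes no assumption on $\theta$.

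\begin{lemma}\label{carry}
Let $\theta,\phi\in\R$ and $0<\delta\le1$. Let $h$ be an integer with $|h|\le\delta N$ and $\|h\theta\|\le\delta q^{-\mu}$. Then $\sigma_\mu((n+h)\theta+\phi)=\sigma_\mu(n\theta+\phi)$ for all but at most $3\delta N$ integers $0\le n<N$.
\end{lemma}

\begin{proof}
Let $h\ne0$. Along a progression $n=n_0+ih$, the numbers $n\theta+\phi$ are congruent modulo $1$ to an arithmetic progression $x_i$ of difference $\pm\|h\theta\|$. An exception requires $\lfloor q^\mu x_{i+1}\rfloor\ne\lfloor q^\mu x_i\rfloor$. By monotonicity, this happens at most $(N/|h|+1)\delta+1$ times in each of the $|h|$ residue classes.
\end{proof}

The \emph{height} of a positive rational number is the maximum of its reduced numerator and denominator. Let $1\in J\subseteq\{1,\dots,d\}$. If $A_j/A_1$ has height at most $D$ for all $j\in J$, then clearing denominators gives
\begin{equation}\label{ht}
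A_j/\gcd(A_i:i\in J)\le D^d\qquad(j\in J).
\end{equation}

\begin{prop}\label{elim}
Let $r\ge0$. Let $u$ be $(N,\eta)$-isolated, $u\le\nu\le CL$, and $B_j\le q^uN^{-\eta}$. Suppose that at most $d'$ of the $d$ numbers $A_j/A_1$ have height $\le N^\eta$, and that Proposition~\ref{gow} holds, for all orders of differencing, for systems of at most $d'$ multipliers. Then, for all $\xi\in\R^{r+1}$,
\begin{equation}\label{el}
\E_{n_1,\dots,n_r<N}\big|\E_{n_0<N}\,e(\beta n_0)\Phi_\nu(\mathbf n+\xi)\big|\ll N^{-c\kappa}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the core and the windows.}
Put $\lambda_0=\lfloor\eta L/(10(64d)^d)\rfloor$ and $\lambda_i=(64d)^i\lambda_0$. The $d$ intervals $(q^{\lambda_i/(32d)},q^{2\lambda_i}]$, $0\le i<d$, are disjoint. Hence one of them, belonging to $\lambda$ say, contains none of the heights of $A_2/A_1,\dots,A_d/A_1$. We have $\lambda\gg L$ and $q^\lambda\le N^{\eta/10}$, so $\lambda<u$.

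Let $J$ be the set of $j$ for which $A_j/A_1$ has height at most $q^{2\lambda}$. Let $A=\gcd(A_j:j\in J)$, and put $R_j=A_j/A$ for $j\in J$. By \eqref{ht}, $R_j\le q^{\lambda/32}$. Set
\[
\theta=Aq^{-u},\qquad G(x)=e\Big(\sum_{j\in J}\alpha_j\sigma_\lambda(R_jx)\Big).
\]
By \eqref{coc}, $F_\nu(y)$ is the product of the \emph{core}
\[
e\Big(\sum_{j\in J}\alpha_j\sigma_\lambda(R_j\theta y+B_jq^{-u})\Big)
\]
and of $t$ \emph{windows} $e\big(\alpha_j\sigma_\mu((A_jy+B_j)q^{-v})\big)$ with $1\le\mu\le\lambda$, where $1\le t\ll1$. A window covers the digit positions $v-\mu,\dots,v-1$. If $j\in J$, these avoid the positions of the core, so that
\begin{equation}\label{disj}
v-\mu\ge u\quad\text{or}\quad v\le u-\lambda.
\end{equation}
Let $\delta\in[q^{-\lambda/2},1]$ be a parameter.

Isolation gives $\|a\theta\|\ge N^{-1+\eta}/R_1$ for $1\le a\le N^\eta$. By the Erd\H os--Tur\'an inequality \cite[Ch.~2]{KN}, every translate of $(n\theta)_{n<N}$ has discrepancy $O(N^{-\eta/2})$. The core equals $G(\theta y)$ unless $\theta y$ lies in a union of $O(q^{2\lambda})$ arcs of total length $O(q^\lambda N^{-\eta})$. Since $q^{2\lambda}N^{-\eta/2}\le\delta$, we may replace the core by $G(\theta y)$ in \eqref{el}, with an error $O(\delta)$.

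\smallskip
\emph{Step 2: a random shift for each window.}
Fix a window and put $\theta'=A_jq^{-v}$. We claim that
\begin{equation}\label{sep}
\|a\theta+b\theta'\|\ge N^{-1+\eta}/R_1\qquad(0<|a|<q^\lambda,\ |b|<q^\mu).
\end{equation}
The number $R_1(a\theta+b\theta')$ is of the form \eqref{gam}, so it suffices to show that it is not zero. If it is zero, then $aA_1q^v=-R_1bA_jq^u$. Comparing the parts coprime to $q$, we see that $A_j/A_1$ has height at most $q^{2\lambda}$. So $j\in J$ and $aq^v=-bR_jq^u$. By \eqref{disj}, either $q^\mu\mid b$ or $q^\lambda\mid a$. Each forces $a=0$, and \eqref{sep} follows.

Let $\mathcal H$ be a largest set of the form $\{0\le h<\delta N:h\theta'\in I'\}$, where $I'\subseteq\R/\Z$ is an arc of length $\delta q^{-\mu}$. Then $|\mathcal H|\gg\delta^2q^{-\mu}N$. Moreover, any arc of length $q^{-\mu}$ contains $h\theta'$ for $O(|\mathcal H|/\delta)$ values $h<\delta N$.

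We use the kernel $K_Q(x)=Q^{-1}\sum_{|a|<Q}(1-|a|/Q)e(ax)$. It satisfies $0\le K_Q(x)\ll\min(1,(Q\|x\|)^{-2})$, and $K_Q(x)\gg1$ for $\|x\|\le1/(2Q)$. Let $I$ be any arc of length $q^{-\lambda}$, and let $\phi,\phi'$ be the centres of $I,I'$. Then
\begin{align*}
\#\{h\in\mathcal H:h\theta\in I\}
&\ll\sum_{h<\delta N}K_{q^\lambda}(h\theta-\phi)K_{q^\mu}(h\theta'-\phi')\\
&\ll q^{-\lambda}|\mathcal H|/\delta+R_1N^{1-\eta}
\ll q^{-\lambda}|\mathcal H|/\delta.
\end{align*}
In the second line, the first term comes from the constant Fourier coefficient of $K_{q^\lambda}$, and the other coefficients are handled by \eqref{sep}.

Let $k=h-h'$, where $h,h'$ are independent and uniform in $\mathcal H$. We have shown that
\begin{equation}\label{shift}
|k|\le\delta N,\qquad\|k\theta'\|\le\delta q^{-\mu},\qquad
\mathbf P(k\theta\in I)\ll\delta^{-1}q^{-\lambda}
\end{equation}
for every arc $I$ of length $q^{-\lambda}$. Let $k_1,\dots,k_t$ be independent shifts of this kind, one for each window.

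\smallskip
\emph{Step 3: removing the windows.}
Let $T:\Z\to\mathbb C$ satisfy $|T|\le1$. Averaging over the translations by $h\in\mathcal H$ and applying the Cauchy--Schwarz inequality, we obtain
\[
|\E_{n<N}T(n)|^2\le\E_k\big|\E_{n<N}\Delta_kT(n)\big|+O(\delta).
\]
We apply this in the variable $n_0$ with $k_1,\dots,k_t$ in turn, using Jensen's inequality for the outer means. The factor $e(\beta n_0)$ disappears at the first step. At the $i$-th step, the $i$-th window occurs through $O(1)$ real translates and their conjugates. By \eqref{shift} and Lemma~\ref{carry}, the operator $\Delta_{k_i}$ turns each of them into $1$, apart from $O(\delta N)$ values of $n_0$. If $S$ denotes the left-hand side of \eqref{el}, we conclude that
\[
S^{2^t}\le\E_{\mathbf x}\big|\E_{n_0<N}\Delta_{\mathbf x}G(\theta(n_0+\xi_0))\big|+O(\delta),
\]
where $\mathbf x=\theta\cdot(n_1+\xi_1,\dots,n_r+\xi_r,k_1,\dots,k_t)$.

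The step function $\Delta_{\mathbf x}G$ has $O(q^{2\lambda})$ jumps modulo $1$. By the discrepancy bound, the inner mean is $\int_0^1\Delta_{\mathbf x}G+O(\delta)$. Put $l_i=\lfloor q^\lambda\{x_i\}\rfloor$. The integral is an average of means over translates of $q^{-\lambda}\Z/\Z$. It is therefore bounded by the supremum in Proposition~\ref{gow}, taken for the multipliers $(R_j)_{j\in J}$, the order $r+t$, and the point $(l_1,\dots,l_{r+t})$.

The $l_i$ are independent. Each value of $l_i$ has probability $O(q^{-\lambda})$ for $i\le r$, by the discrepancy bound, and $O(\delta^{-1}q^{-\lambda})$ for $i>r$, by \eqref{shift}. As $1\in J$ and $|J|\le d'$, we get
\[
S^{2^t}\ll\delta^{-t}q^{-c_1\kappa\lambda}+\delta,
\]
where we may assume $c_1\le1$. The choice $\delta=q^{-c_1\kappa\lambda/(t+1)}$ proves \eqref{el}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gow}]
Assume the result for fewer than $d$ multipliers, and let $\lambda\ge32$. Put $A=\max_jA_j$ and $\rho=\lceil\log_qA\rceil\le\lambda/16$.

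\smallskip
\emph{Step 1: reduction to one block.}
Let $\nu>\tau\ge1$ be integers to be chosen, and put $N=q^{\nu-\tau}$. By the \emph{forms} we mean the linear forms
\[
\ell(\mathbf y)=A_j(y_0+\omega_1y_1+\dots+\omega_ry_r),\qquad\omega\in\{0,1\}^r,\ 1\le j\le d.
\]
Call $\mathbf z\in\{0,\dots,q^\tau-1\}^{r+1}$ \emph{blocking} if every $\lfloor\ell\rfloor$ is constant on the cube $q^{-\tau}(\mathbf z+[0,1)^{r+1})$. If $\mathbf z$ is not blocking, then some form satisfies $\|\ell\|\le(r+1)Aq^{-\tau}$ on the whole cube. Each form is uniformly distributed modulo $1$ on $[0,1)^{r+1}$, so the proportion of such $\mathbf z$ is $O(Aq^{-\tau})$.

Let $\mathbf z',\mathbf z$ and $m_1,\dots,m_r<N$ be independent and uniform. Define the random variable
\[
w(\alpha)=\big|\E_{m_0<N}\Phi_\nu(\mathbf m+N\mathbf z+q^{-\tau}\mathbf z')\big|
\]
if $\mathbf z'$ and $\mathbf z$ are both blocking, and $w(\alpha)=1$ otherwise. We claim that the quantity to be estimated is at most
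\begin{equation}\label{prod}
\big(\E w(\alpha)\big)^{\lfloor\lambda/(2\nu)\rfloor}.
\end{equation}

To see this, expand $\mathbf n=\sum_{i\ge0}\mathbf n^{(i)}q^{i\nu}$ in base $q^\nu$, and write $\mathbf n^{(i)}=\mathbf m^{(i)}+N\mathbf z^{(i)}$, where the entries of $\mathbf m^{(i)}$ are less than $N$. Put $\xi^{(0)}=\xi$ and $\xi^{(i+1)}=(\mathbf n^{(i)}+\xi^{(i)})q^{-\nu}$, so that $\xi^{(i+1)}$ lies in the cube of $\mathbf z^{(i)}$. By \eqref{coc}, $\Phi_\lambda(\mathbf n+\xi)$ is the product of the factors $\Phi_\nu(\mathbf n^{(i)}+\xi^{(i)})$, $0\le i<\lfloor\lambda/\nu\rfloor$, and of one shorter factor of the same kind. The $i$-th factor depends on $\xi^{(i)}$ only through the carries $\lfloor\ell(\xi^{(i)})\rfloor$. These carries and $\mathbf n^{(i)}$ determine the next carries.

Fix $\xi$, $n_1,\dots,n_r$ and all $\mathbf z^{(i)}$. Suppose that $\mathbf z^{(i-1)}$ and $\mathbf z^{(i)}$ are blocking. Then the $i$-th factor equals $\Phi_\nu(\mathbf m^{(i)}+N\mathbf z^{(i)}+q^{-\tau}\mathbf z^{(i-1)})$. It depends on no free variable other than $m^{(i)}_0$, and no other factor depends on $m_0^{(i)}$. Hence the conditional mean of $\Phi_\lambda$ is bounded by the product of the corresponding copies of $w(\alpha)$ over the odd $i<\lfloor\lambda/\nu\rfloor$. These copies are independent and do not involve $\xi$. This proves the claim.

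\smallskip
\emph{Step 2: large multipliers.}
Let $\rho$ be large; in particular $d\ge2$. Take $\tau=2\rho$ and $\nu=5\rho$, so that $A\le N^{1/3}$. Reorder the indices so that $\kappa=\kappa^*$. Case (ii) of Lemma~\ref{iso} gives an $(N,\eta)$-isolated $u\le\nu$, and we may take $\eta\le1/(6d)$. If all $A_j/A_1$ had height at most $N^\eta$, then \eqref{ht} would give $A\le q^{\rho/2}$, which is false. So Proposition~\ref{elim} applies with $d'=d-1$, and for all $\alpha$ we have
\[
\E w(\alpha)\ll q^{-\rho}+N^{-c\kappa^*}\ll q^{-2c_2\kappa^*\rho}.
\]
Thus there is a constant $T$ such that $\E w(\alpha)\le q^{-c_2\kappa^*\rho}\le1/2$ whenever $\kappa^*\rho\ge T$.

Now let $0<\kappa^*\rho<T$, and assume $\rho\ge16T$. Put $k=\lceil(T/(\kappa^*\rho))^{1/2}\rceil$. Then $k\sqrt{\kappa^*}\le1/2$, so replacing $\alpha$ by $k\alpha$ multiplies $\kappa^*$ by $k^2$. Hence $\E w(k\alpha)\le1/2$. The inequality $1-\cos kx\le k^2(1-\cos x)$ shows that
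\[
1-|\E e(kY)|\le k^2(1-|\E e(Y)|)
\]
for every real random variable $Y$. It follows that
\[
1-\E w(\alpha)\ge\frac1{2k^2}\ge\frac{\kappa^*\rho}{8T}.
\]
In all cases $\E w(\alpha)\le q^{-c_3\kappa^*\rho}$. The exponent in \eqref{prod} is at least $\lambda/(20\rho)$, so the proposition holds when $\rho$ exceeds a constant $\rho_0$.

\smallskip
\emph{Step 3: bounded multipliers.}
Finitely many systems have $\rho\le\rho_0$, and we treat each separately. As in \cite{DK,KW}, we use that a long run of zeros separates digit sums. Choose $\tau$ with $q^\tau\ge(r+1)A$, so that $\mathbf 0$ is blocking. On the event that $\mathbf z=\mathbf z'=\mathbf 0$ and $m_1=\dots=m_r=1$, we have $w(\alpha)=|\E_{m<N}e(\psi(m))|$, where $\psi$ is the $r$-th forward difference of $\sum_j\alpha_js_q(A_jm)$.

Let $v_q(m)$ be the exponent of the largest power of $q$ dividing $m$. Since $s_q(m)-s_q(m-1)=1-(q-1)v_q(m)$, we have
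\[
\psi(m)=\mathrm{const}+(q-1)\sum_{j=1}^d\alpha_j\sum_{i=1}^{rA_j}b_{j,i}\,v_q(A_jm+i)
\]
with integers $b_{j,i}$, where $b_{j,1}=\pm1$. Fix $j$, and choose integers $x_k\ge0$ with $A_jx_k+1\equiv q^k\pmod{q^{k+1}}$. The identity
\[
A_j(A_{j'}x_k+i)=A_{j'}(A_jx_k+1)+(iA_j-A_{j'})
\]
shows that $v_q(A_{j'}x_k+i)$ equals $k$ if $A_{j'}=iA_j$, and is eventually constant otherwise. So, for a large $k$, the difference $\psi(x_{k+1})-\psi(x_k)$ equals $\pm(q-1)\alpha_j$ plus an integer combination of the $(q-1)\alpha_{j'}$ with $A_{j'}>A_j$.

This system of $d$ relations is triangular. Choose the constant $\nu$ so large that $N$ exceeds the $2d$ integers used in it. Then
\[
\kappa^*\ll\max_{m,m'<N}\|\psi(m)-\psi(m')\|^2\ll1-|\E_{m<N}e(\psi(m))|.
\]
The event considered has probability $\gg1$. Hence $\E w(\alpha)\le1-c_4\kappa^*$, and \eqref{prod} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
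Apply Proposition~\ref{elim} with $r=0$, $d'=d$, $\xi=0$ and $\nu=\lceil(C+2)L\rceil$, noting that $f(n)=e(\beta n)F_\nu(n)$ for $n<N$. For the last assertion, use instead the shift $0$ and $\xi=B_1/A_1$.
\end{proof}

\section{Digit sums of multiples of primes}\label{S3}

Sums over primes require no additional hypothesis. Let $\Lambda$ be the von Mangoldt function.

\begin{theo}\label{primes}
Let $A_j\le N^C$, let $u$ be $(N,\eta)$-isolated, and let $B_j\le q^uN^{-\eta}$. Then
\begin{equation}\label{pest}
\sum_{1\le n<N}\Lambda(n)f(n)\ll N^{1-c\kappa}(\log N)^5 .
\end{equation}
In particular, \eqref{pest} holds under either hypothesis of Theorem~\ref{main}.
\end{theo}

By partial summation over $[N^{1-\ep/2},N]$, Corollary~\ref{res} remains true when $n$ is restricted to primes, with main term $\pi(N)/(m_1\cdots m_d)$. Thus every pattern of residues of \eqref{vec} modulo $m_1,\dots,m_d$ is attained at a prime $n\ll(\max_jA_j)^{1+\ep}$. By \eqref{sharp}, the exponent $1$ is optimal. For one multiplier, $q=m_1=2$ and integers $n$, see \cite{MSS}.

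\begin{proof}
We may assume $\eta\le1/10$. Put $\eta'=\eta/20$. Let $1\le M\le N^{2/3}$ and $N'=N/M$, and let $m,m'$ run through the integers in $[M,2M)$ coprime to $q$. We first show that isolation is inherited:
\begin{enumerate}
\item[(a)] for all but $O(MN^{-\eta/10})$ values of $m$, the integer $u$ is $(N',\eta')$-isolated for $(mA_1,\dots,mA_d)$;
\item[(b)] if $M\ge N^{1/3}$, then for all but $O(M^2N^{-\eta/10})$ pairs $(m,m')$, the numbers $mA_1,\dots,mA_d,m'A_1,\dots,m'A_d$ are distinct and $u$ is $(N',\eta')$-isolated for them.
\end{enumerate}

Put $\rho=2N'^{-1+\eta'}$, so that $\rho\le\min(N^{-1/4},2MN^{-1+\eta'})$. Let $\gamma\ne0$ be of the form \eqref{gam} with $|a|,|b|\le N^{\eta'}$. By hypothesis,
\begin{equation}\label{lg}
\|l\gamma\|\ge N^{-1+\eta}\qquad(1\le l\le N^{\eta/2}).
\end{equation}
If $2M\le N^{\eta/2}$, it follows that $\|m\gamma\|>\rho$ for every $m$. If $2M>N^{\eta/2}$, we claim that, for every real $\phi$,
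\begin{equation}\label{few}
\#\{m:\|m\gamma+\phi\|\le\rho\}\le MN^{-\eta/4}+1\ll MN^{-\eta/4}.
\end{equation}
Otherwise two solutions differ by some $l\le N^{\eta/4}$. By \eqref{lg}, $\tau=\|l\gamma\|$ lies in $[N^{-1+\eta},2\rho]$. In each residue class modulo $l$, the points $m\gamma+\phi$ advance in steps of length $\tau$. So the number of solutions is at most
\[
l\Big(\frac{M\tau}{l}+2\Big)\frac{4\rho}{\tau}
\le4MN^{-1/4}+16MN^{\eta'-3\eta/4}<MN^{-\eta/4},
\]
a contradiction.

In testing isolation, the second term is at most $\rho/2$ in absolute value if $q^v>N^{C+4}$. Such $v$ are therefore covered by the case $b=0$, and $O(N^{2\eta'}\log N)$ quadruples $(a,b,j,v)$ remain. Summing \eqref{few} over them with $\phi=0$ gives (a). For (b) we also fix $m'$ and use $\gamma=aA_1q^{-u}$ and $\phi=bm'A_jq^{-v}$. Distinctness excludes at most $d^2$ further values of $m$ for each $m'$.

Let $f_0$ be the product of $f$ and the indicator function of the integers coprime to $q$. This indicator is a linear combination of $q$ linear phases. For non-exceptional $m$ and $(m,m')$ we apply Theorem~\ref{crit} at length $N'\ge N^{1/3}$. As that estimate is uniform in $\beta$, it extends to subintervals of $[0,N')$ at the cost of a factor $\log N$. With $\delta=N^{-c\kappa}\log N$, and with $I$ running through these subintervals, we obtain
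\begin{gather*}
\sum_m\max_I\Big|\sum_{n\in I}f_0(mn)\Big|\ll\delta N\qquad(M\le N^{2/3}),\\
\sum_{m,m'}\max_I\Big|\sum_{n\in I}f_0(mn)\overline{f_0(m'n)}\Big|\ll\delta MN\qquad(N^{1/3}\le M\le N^{2/3}).
\end{gather*}
Vaughan's identity with both parameters equal to $N^{1/3}$ (see \cite[\S13.4]{IK}), together with the Cauchy--Schwarz inequality in the bilinear part, now gives
\[
\sum_{1\le n<N}\Lambda(n)f_0(n)\ll N^{1/3}+\delta^{1/2}N(\log N)^4 .
\]
Replacing $f_0$ by $f$ changes the sum by $O(\log N)$.
\end{proof}

\section{Multipliers larger than $N$}\label{S4}

The example \eqref{sharp} depends on a long run of equal digits in the multiplier. For a single multiplier, runs of this kind in its small multiples are the only obstruction.

\begin{theo}\label{large}
Fix $C>0$, $0<\ep<1/2$ and a finite set $\mathcal P$ of primes not dividing $q$.
\begin{enumerate}
\item[(i)] Let $A\le N^C$ be coprime to $q$. Then
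\begin{equation}\label{lod}
\max_{0\le B<A}\Big|\sum_{n<N}e\big(\alpha s_q(An+B)\big)\Big|\ll N^{1-c\|(q-1)\alpha\|^2}\qquad(\alpha\in\R),
\end{equation}
unless $bA=kq^w+l$ for some integers $1\le b\le N^\ep$, $k,w\ge1$ and $0<|l|\le q^wN^{-1+\ep}$. For $D\le N^C$, the estimate \eqref{lod} holds for all but $O(DN^{-1+\ep})$ of the $A\le D$ coprime to $q$.
\item[(ii)] The estimate \eqref{lod} holds for every $A\le N^C$ composed of primes in $\mathcal P$. The estimates \eqref{est} and \eqref{pest} hold, with $B_j=0$, for all multipliers $A_j\le N^C$ composed of primes in $\mathcal P$.
\end{enumerate}
\end{theo}

Part (i) refines, for odd moduli, Spiegelhofer's theorem \cite{Sp} that the Thue--Morse sequence has level of distribution $1$. In (ii) the implied constants also depend on $\mathcal P$, and they are ineffective.

\begin{proof}
Put $\eta=\ep/60$ and $u=\lceil10\eta L\rceil$. Suppose that $u$ is not $(N,\eta)$-isolated for $(A_1,\dots,A_d)$. We claim that, for some $j$, one of the following holds:
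\begin{enumerate}
\item[(A)] $aA_1+bA_j$ is a non-zero multiple of $q^u$, where $0<|a|,|b|\le N^{2\eta}$;
\item[(B)] $bA_j=kq^w+l$, where $1\le b\le N^\eta$, $k,w\ge1$ and $0<|l|\le q^wN^{-1+12\eta}$.
\end{enumerate}
Let $\gamma\ne0$ in \eqref{gam} satisfy $\|\gamma\|<N^{-1+\eta}$. Since $q^u\nmid a$, we have
\begin{equation}\label{first}
\|aA_1q^{-u}\|\ge q^{-u}>2\|\gamma\|,
\end{equation}
so $b\ne0$, and we may assume $b>0$.

If $q^v\le q^uN^\eta$, then $\gamma$ has denominator at most $qN^{11\eta}$, so it is an integer. As in Lemma~\ref{iso}, this gives $q^v\ge q^uN^{-\eta}$. Multiplication by $q^{\max(u,v)}$ yields (A).

Otherwise put $w=v-u$. Then $\|bA_jq^{-w}\|\le q^u\|\gamma\|$, so $bA_j=kq^w+l$ with $k\ge0$ and $|l|\le q^v\|\gamma\|$. Here $l\ne0$, because $q^w>b$. If $k=0$, then $bA_jq^{-v}\le\|\gamma\|$, which contradicts \eqref{first}. So (B) holds.

For $d=1$, (A) is impossible, since $q^u>2N^{2\eta}$. Thus Theorem~\ref{crit} gives \eqref{lod} unless (B) holds. For $A\le D$ there are $O(N^\eta\log N)$ choices of $(b,w)$ in (B), and for each of them $O(DN^{-1+13\eta})$ choices of $(k,l)$. This proves (i).

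For (ii), let $[X]$ be the largest divisor of $X$ that is coprime to $q$ and to the primes in $\mathcal P$. Ridout's theorem (\cite{Ri}; see also \cite{Ev}) states that, for every $\delta>0$, coprime non-zero integers with $X+Y=Z$ satisfy
\[
[XYZ]\gg_{q,\mathcal P,\delta}H^{1-\delta},\qquad H=\max(|X|,|Y|,|Z|).
\]
Divide the equation in (A) or (B) by the greatest common divisor of its terms. In case (A) we get $[XY]\le N^{4\eta}$ and $[Z]\le|Z|N^{2\eta}q^{-u}$. In case (B), with $X$ and $Y$ coming from $kq^w$ and $l$, we get $[X]\le|X|N^\eta q^{-w}$, $[Y]\le q^wN^{-1+12\eta}$ and $[Z]\le N^\eta$. In both cases $[XYZ]\le HN^{-4\eta}$, while $H\le N^{C+1}$. This contradicts Ridout's theorem with $\delta=\eta/(C+1)$. So $u$ is isolated, and Theorems~\ref{crit} and~\ref{primes} apply.
\end{proof}

\section{A local limit theorem}\label{S5}

As in \cite{DK}, let
\[
\Sigma=\Big(\frac{q^2-1}{12}\,\frac{\gcd(A_i,A_j)^2}{A_iA_j}\Big)_{1\le i,j\le d}.
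\]
Let $\varphi_N$ be the Gaussian density with mean $\big(\frac{q-1}2\log_q(A_jN)\big)_j$ and covariance matrix $L\Sigma$. For $\mathbf k\in\Z^d$, let $\varrho(\mathbf k)$ be the number of residues $h$ modulo $q-1$ with $A_jh\equiv k_j$ for all $j$.

\begin{theo}\label{llt}
Let $N\to\infty$, and let the multipliers vary with $N$ so that $\log A_j=o(\log N)$. Then, uniformly for $\mathbf k\in\Z^d$,
\[
\frac1N\#\{n<N:s_q(A_jn)=k_j,\ 1\le j\le d\}
=(q-1)^{d-1}\varrho(\mathbf k)\varphi_N(\mathbf k)+o(L^{-d/2}).
\]
\end{theo}

\begin{proof}
The function $\chi(x)=\lfloor q\{x\}\rfloor-\frac{q-1}2$ has Fourier coefficient $-q/(2\pi il)$ at $l$ if $q\nmid l$, and $0$ otherwise. For $\mathbf t\in\R^d$ put $g(x)=\sum_jt_j\chi(A_jx)$. Parseval's identity gives $\int_0^1g^2=\mathbf t\Sigma\mathbf t^{T}$. The coefficient of $g$ at $A_j$ has modulus $\frac q{2\pi}|\sum_{A_i\mid A_j}t_iA_i/A_j|$. These sums form a unitriangular system with entries in $[0,1]$, so $\mathbf t\Sigma\mathbf t^T\gg|\mathbf t|^2$. Passing to a subsequence, we may assume that $\Sigma$ tends to a positive definite matrix.

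Fix $h$, and let $n<N$ be uniformly distributed subject to $n\equiv h\pmod{q-1}$. With $\lambda=\lfloor L-\sqrt L\rfloor$, we have
\[
s_q(A_jn)=\sigma_\lambda(A_jnq^{-\lambda})+s_q(\lfloor A_jnq^{-\lambda}\rfloor).
\]
The integer $\lfloor A_jnq^{-\lambda}\rfloor$ is less than $K_j=A_jNq^{-\lambda}$, it takes each value with probability $O(1/K_j)$, and $\log K_j=o(L)$. By the classical bound $\sum_{m<K}(s_q(m)-\frac{q-1}2\log_qK)^2\ll K\log K$, the second summand is $\frac{q-1}2\log_qK_j+o(\sqrt L)$ in probability.

In the first summand we may take $n$ uniform modulo $q^\lambda$, with an error $o(1)$ in total variation. The centred linear combination with coefficients $t_j$ is $\sum_{k=1}^\lambda X_k$, where $X_k=g(nq^{-k})$. Since $A_j$ is coprime to $q$, each of the lowest $\lambda$ digits of $A_jn$ is uniform given the digits of $n$ below it. So the $X_k$ are bounded martingale differences.

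Put $\tau=\lceil\log_q\max_jA_j+\sqrt L\rceil=o(L)$. The step function $g$ has $O(\max_jA_j)$ jumps modulo $1$. Hence, for $k\ge\tau$ and outside an event of probability $o(1)$, the value $X_k$ is determined by the first $\tau$ digits of $\{nq^{-k}\}$. It follows that $\E X_k^2=\int_0^1g^2+o(1)$ for $k\ge\tau$, and that $X_k^2$ and $X_{k'}^2$ have covariance $o(1)$ if $k'\ge k+\tau$. Therefore $\lambda^{-1}\sum_kX_k^2-\mathbf t\Sigma\mathbf t^T\to0$ in probability. By the martingale central limit theorem \cite[Theorem~3.2]{HH}, the vector \eqref{vec} is asymptotically normal on our residue class, with the stated mean and covariance.

Now let $k_j\equiv A_jh\pmod{q-1}$ for all $j$. Fourier inversion shows that the contribution of the class $h$ to the left-hand side of the theorem is
\[
(q-1)^d\int_{\max_j|\alpha_j|\le\frac1{2(q-1)}}\ \frac1N\sum_{\substack{n<N\\ n\equiv h\ (q-1)}}e\Big(\sum_j\alpha_j\big(s_q(A_jn)-k_j\big)\Big)\,d\alpha .
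\]
We detect the congruence by linear phases and apply case (ii) of Theorem~\ref{main}, with the largest $|\alpha_j|$ in the first place. The integrand is then $O(\exp(-c_1L|\alpha|^2))$. Substituting $\alpha=\mathbf t/\sqrt L$ and using dominated convergence, we obtain $(q-1)^{d-1}\varphi_N(\mathbf k)+o(L^{-d/2})$, uniformly in $\mathbf k$. The classes $h$ that violate one of the congruences contribute nothing.
\end{proof}

\section{Valuations of Catalan-like sequences}\label{S6}

Fix a prime $p$ and positive integers $r,s$, and consider
\[
U(n)=\frac{(C_1n)!\cdots(C_rn)!}{(D_1n)!\cdots(D_sn)!},
\qquad\sum_iC_i=\sum_iD_i,
\]
with positive integers $C_i,D_i$. For $p\nmid A$, let $b_A$ be the number of $D_i$ of the form $Ap^k$, minus the number of $C_i$ of that form. Legendre's formula gives
\begin{equation}\label{leg}
v_p(U(n))=\frac1{p-1}\sum_Ab_A\,s_p(An).
\end{equation}
We assume that not all $b_A$ vanish, which is automatic when $r\ne s$.

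\begin{cor}
The following statements hold uniformly for $C_i,D_i\le N^{1-\ep}$.
\begin{enumerate}
\item[(i)] If $m$ is fixed and coprime to the greatest common divisor of the $b_A$, then $v_p(U(n))$ is equidistributed modulo $m$, with a power saving, both over the integers and over the primes $n<N$.
\item[(ii)] Each value of $v_p(U(n))$ is taken by $O(N/\sqrt{\log N})$ integers $n<N$. In particular, if $U$ is integer-valued, then $p^k$ divides $U(n)$ for all but $O(kN/\sqrt{\log N})$ integers $n<N$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{leg}, $e(\theta v_p(U(n)))$ is a function $f(n)$ with $q=p$ and $(p-1)\alpha_A=\theta b_A$. For (i), take $\theta=h/m$ with $0<h<m$. Not all $\theta b_A$ are integers, so Theorems~\ref{main} and~\ref{primes} give a power saving. For (ii), let $A$ be the largest multiplier with $b_A\ne0$. By Theorem~\ref{main}, the number of $n<N$ with a given valuation is
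\[
\ll\int_0^1N^{1-c\|\theta b_A\|^2}\,d\theta\ll\frac N{\sqrt{\log N}}.\qedhere
\]
\end{proof}

\begin{ex}
Let $A,B\le N^{1-\ep}$ with $p\nmid AB(A+B)$. For $U(n)=\binom{(A+B)n}{An}$ we have $b_{A+B}=-1$. So the exponent of $p$ in this binomial coefficient is equidistributed modulo every fixed $m$, as $n$ runs through the integers or the primes below $N$.
\end{ex}

\end{document}
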